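\documentclass[12pt,leqno]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Rep}{\mathcal{R}}
\newcommand{\Bdd}{\mathcal{L}}
\newcommand{\Cpt}{\mathcal{K}}
\newcommand{\cat}{\textnormal{CAT}}

\begin{document}
\title{\large\scshape Banach Algebra K-Amenability for Groups Acting on CAT(0) Cubical Spaces}
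\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In 1983 Joachim Cuntz \cite{Cuntz} introduced $K$-amenability to explain why the full and reduced $C^*$-algebras of a free group have the same $K$-theory. Julg and Valette \cite{JV} traced the phenomenon to a deformation of unitary representations attached to a tree, which was also studied by Pytlik and Szwarc \cite{PS}. Brodzki, Guentner and Higson \cite{BGH} carried the deformation into higher dimensions. They deduced that second countable, locally compact groups acting properly on bounded geometry $\cat(0)$ cube complexes are $K$-amenable, so that their full and reduced crossed products have the same $K$-theory for every coefficient $C^*$-algebra. By a theorem of Higson and Kasparov \cite{HK}, the same is true of all groups with the Haagerup property.

The full and reduced norms are only two of many natural norms on a convolution algebra. Others come from representations on $L^p$-spaces, on Orlicz spaces, or on the classes of Banach spaces that occur in the theory of strong property T \cite{LafforgueT}. The purpose of this paper is to show that for cubical groups, and in fact for all groups with the Haagerup property, these completions too have one and the same $K$-theory, and that the coefficients may be taken in any Banach algebra.

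Some condition on the norm is needed, even among $C^*$-norms. We shall call a completion \emph{absorbing} if, roughly speaking, it is defined by representations that can be tensored with arbitrary unitary representations, for \emph{some} choice of tensor norm. The representations may grow like a weight $w$; for isometric ones we can take $w=1$. See Definition~\ref{def-absorbing}.

\begin{theoremA}
Let $G$ be a second countable, locally compact group that acts metrically properly on a $\cat(0)$ cube complex, of any dimension, or more generally has the Haagerup property. Let $A$ be any Banach algebra with a continuous isometric action of $G$. For every absorbing completion $\B$ of $C_c(G,A)$, with weight $w$, the natural maps
\[
K_*(L^1(G,A))\longleftarrow K_*(L^1_w(G,A))\longrightarrow K_*(\B)
\]
are isomorphisms.
\end{theoremA}

The full and reduced $C^*$-crossed products are absorbing, so the theorem contains the isomorphism that $K$-amenability was designed to produce. The full and reduced $L^p$-crossed products are absorbing as well, for every $p\in[1,\infty)$ and every coefficient $L^p$-operator algebra.

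Positive-definite functions act on an absorbing completion as bounded pointwise multipliers. It is natural to ask whether this intrinsic, and strictly weaker, condition is already sufficient. Here Kasparov's theory is of no direct use, since there is no longer an algebra in which to form the tensor product with a Fredholm module. We shall return instead to the Julg-Valette homotopy, and prove the following result.

\begin{theoremB}
Let $G$ be a countable group that acts properly on a bounded geometry $\cat(0)$ cube complex, in such a way that no hyperplane crosses one of its translates. Let $A$ be any Banach algebra with an isometric action of $G$. Let $\B$ be any Banach algebra completion of $C_c(G,A)$ for which there is a constant $c$ with
\[
c^{-1}\|a\|\le \|a\delta_g\|\le c\|a\|
\qquad\text{and}\qquad
\|\varphi f\|\le c\,\varphi(e)\|f\|
\]
for all $a\in A$, $g\in G$, $f\in C_c(G,A)$ and all positive-definite functions $\varphi$. Then $K_*(\ell^1(G,A))\to K_*(\B)$ is an isomorphism.
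\end{theoremB}

This applies to all subgroups of finitely generated right-angled Artin and Coxeter groups, and so to the fundamental groups of compact special cube complexes \cite{HW}. It also applies to all discrete subgroups of finite products of automorphism groups of bounded degree trees. We have not been able to remove the hypothesis on hyperplanes from Theorem~B. For groups that do not satisfy it, Theorem~A is the best that we can prove.

Several special cases of Theorem~A are known. Lafforgue \cite{Lafforgue} computed the $K$-theory of unconditional completions, such as $L^1(G,A)$, when $A$ is a $C^*$-algebra, and Paravicini \cite{Paravicini} studied them for proper Banach coefficient algebras. Buss, Echterhoff and Willett \cite{BEW} treated the exotic $C^*$-completions that come from correspondence functors. The $L^p$-crossed products were introduced by Phillips \cite{Phillips}. Their $K$-theory was studied by Chung \cite{Chung} under a hypothesis of finite dynamical complexity, and by Liao and Yu \cite{LiaoYu}, for scalar coefficients, under a hypothesis of rapid decay. Closest to our work is the recent preprint \cite{Canonical} on twisted $L^p$-groupoid algebras. Its results include the case of Theorem~A in which $G$ is countable and discrete, $A=C_0(Y)$, and $\B$ is a full or reduced $L^p$-crossed product. Theorem~A removes all three restrictions. Its proof uses the Higson-Kasparov theorem, whereas the proof of Theorem~B is elementary.

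The paper is arranged as follows. We shall define absorbing completions and give examples in Section~2. In Section~3 we shall extend each of them to a functor on Kasparov's category, and in Section~4 we shall prove Theorem~A. Section~5 turns the Julg-Valette homotopy into a deformation of invertible matrices, and Section~6 applies it to prove Theorem~B.

\section{Absorbing Completions}

Throughout the paper $G$ will be a second countable, locally compact group. The letter $A$ will denote a complex Banach algebra, with or without unit, on which $G$ acts strongly continuously by isometric automorphisms. The product on $C_c(G,A)$ is
\[
(ff')(g)=\int_G f(s)\,s\bigl(f'(s^{-1}g)\bigr)\,ds .
\]
A \emph{completion} of this algebra is its Hausdorff completion in a submultiplicative seminorm. We shall not distinguish between equivalent seminorms. A \emph{weight} is a continuous submultiplicative function $w\colon G\to[1,\infty)$, and $L^1_w(G,A)$ is the completion in the norm $\int\|f(g)\|w(g)\,dg$.

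A \emph{covariant representation} on a Banach space $E$ consists of a bounded homomorphism $\pi\colon A\to\Bdd(E)$ and a strongly continuous representation $v$ of $G$ on $E$, with $v_g\pi(a)v_g^{-1}=\pi(g(a))$.

\begin{definition}\label{def-controlled}
A family of covariant representations is \emph{controlled by the weight $w$} if
\begin{enumerate}[(a)]
\item $\|v_g\|\le w(g)$ for every member of the family;
\item the supremum of $\|\pi(a)\|$ over the family is an equivalent norm on $A$; and
\item either all the operators $v_g$ are isometries, or $G$ acts trivially on $A$.
\end{enumerate}
\end{definition}

Let $\Omega$ be a standard $\sigma$-finite measure space with a measure-preserving action of $G$, and let $1\le p<\infty$. A covariant representation on $E$ induces one on $L^p(\Omega;E)$, in which $A$ acts pointwise and $(g\xi)(\omega)=v_g\xi(g^{-1}\omega)$. When $\Omega=G$ we use left translation and left Haar measure.

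We shall fix a separable, infinite-dimensional Hilbert space $H$.

\begin{definition}
An \emph{amplified representation} is a covariant representation on a Banach space $F$, together with a unital contractive homomorphism $\Bdd(H)\to\Bdd(F)$ whose range commutes with $\pi$ and $v$, and for which $\Cpt(H)F$ spans a dense subspace of $F$.
\end{definition}

The model is a completed tensor product $E\otimes H$. We shall use the same symbol for an operator on $H$ and its image in $\Bdd(F)$. Thanks to the density condition, every strongly continuous unitary representation of $G$ on $H$ acts strongly continuously on $F$. If $F$ is amplified then so is $L^p(G;F)$, with $\Bdd(H)$ acting pointwise.

\begin{definition}\label{def-absorbing}
Let $\W$ be a family of amplified representations controlled by $w$. If $G$ is not discrete, assume also that for each $F\in\W$ there is some $p\in[1,\infty)$ with $L^p(G;F)\in\W$. Define
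\[
\|f\|_\W=\sup_{F\in\W}\ \sup_u\ \Bigl\|\int_G\pi(f(g))\,v_gu_g\,dg\Bigr\|_{\Bdd(F)},
\]
where $u$ ranges over the unitary representations of $G$ on $H$. A completion of $C_c(G,A)$ is \emph{absorbing, with weight $w$}, if it is defined by a seminorm of this form.
\end{definition}

Most examples are supplied by the next result. It rests on the Gaussian embedding of Hilbert space into $L^p$, a classical device whose use in this area goes back to Herz \cite{Herz}.

\begin{proposition}\label{prop-gaussian}
Let $\Rep$ be a family of covariant representations controlled by $w$. Suppose that for each $E\in\Rep$ there is some $p\in[1,\infty)$ such that $L^p(\Omega;E)\in\Rep$ for every $\Omega$ as above. Then the completion in the seminorm
\[
\|f\|_\Rep=\sup_{E\in\Rep}\Bigl\|\int_G\pi(f(g))\,v_g\,dg\Bigr\|
\]
is absorbing, with weight $w$.
\end{proposition}

\begin{proof}
Given $E$ and $p$, let $E[H]$ be the completion of the algebraic tensor product $E\odot H$ in the norm
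\[
\Bigl\|\sum x_i\otimes e_i\Bigr\|=\Bigl(\mathbb E\,\bigl\|\textstyle\sum Z_ix_i\bigr\|^p\Bigr)^{1/p}.
\]
Here the $e_i$ are orthonormal and the $Z_i$ are independent standard complex Gaussian variables. By the unitary invariance of Gaussian measure, the norm is well defined and the unitary operators on $H$ act isometrically. Every operator on $H$ of norm less than one is a convex combination of unitaries, so $\Bdd(H)$ acts contractively. Moreover $\|S\otimes1\|=\|S\|$ for $S\in\Bdd(E)$. It follows that the family $\W$ of all the spaces $L^p(G^k;E[H])$, with $E\in\Rep$ and $k\ge0$, satisfies the requirements of Definition~\ref{def-absorbing}. Taking $k=0$ and $u$ trivial, we see that $\|f\|_\Rep\le\|f\|_\W$.

Now let $u$ be any unitary representation on $H$. The Gaussian construction \cite[Appendix A.7]{BHV}, applied to the underlying orthogonal representation, gives a probability measure-preserving $G$-space $\Omega$ and an equivariant real-linear isometry $\xi\mapsto X_\xi$ from $H$ to a space of centered Gaussian variables on $\Omega$. The map $\xi\mapsto (X_\xi-iX_{i\xi})/\sqrt2$ is complex-linear, and carries orthonormal families to independent standard complex Gaussians. It therefore embeds $L^p(G^k;E[H])$, with the representation $(\pi,vu)$, isometrically and equivariantly into $L^p(G^k\times\Omega;E)$. Hence $\|f\|_\W\le\|f\|_\Rep$.
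\end{proof}

\begin{examples}\label{examples}
The proposition shows that the following completions are absorbing.
\begin{enumerate}[(a)]
\item The algebra $L^1(G,A)$, with any weight. Take all covariant representations with $\pi$ contractive and $v$ isometric.
\item The full crossed product of a $C^*$-algebra, and the full crossed product $F^p(G,A)$ of \cite{Phillips}, where $A$ is a closed, nondegenerate algebra of operators on a $\sigma$-finite $L^p$-space. Take the representations that define them.
\item The completion in any family of regular representations on spaces $L^p(G;E)$, induced from representations of $A$ that together define its norm. Indeed, by Fell's absorption argument, $L^p(\Omega;L^p(G;E))$ is isometrically equivalent to the same space with $G$ acting trivially on $\Omega$. So adding these spaces to the family does not change the norm. This includes the reduced $C^*$-crossed product and the reduced crossed product $F^p_r(G,A)$.
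\item For $A=\C$, the completion in all representations with $\|v_g\|\le w(g)$ on a nonempty class of nonzero Banach spaces that is closed under $E\mapsto L^2(\Omega;E)$. Compare \cite{LafforgueT}.
\item The completion in the supremum of any collection of the norms in (a)--(c).
\end{enumerate}
\end{examples}

Other tensor norms give other examples.

\begin{example}
Let $G$ be discrete. Let $Y$ be a Banach space of functions on $G$ in which the $\delta_g$ form a $1$-unconditional basis and left translations are isometric, for instance a separable Orlicz or Lorentz sequence space. Then the closure of $\C[G]$ in $\Bdd(Y)$ is absorbing. To see this, let $F$ be the space of functions $\xi\colon G\to H$ with $\|\xi(\,\cdot\,)\|\in Y$. The isometry $\xi(g)\mapsto u_g\xi(g)$ intertwines $\lambda\otimes 1$ and $\lambda\otimes u$. By Krivine's form of Grothendieck's inequality \cite[Theorem 1.f.14]{LT}, the norm of $S\otimes1$ on $F$ is at most a universal constant times the norm of $S$ on $Y$. So we can take $\W=\{F\}$.
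\end{example}

\section{Descent}

In this section and the next we shall fix a family $\W$ as in Definition~\ref{def-absorbing}, and denote the associated completion by $\B$. The algebra $A$ need not have anything to do with Hilbert space. Our plan is to keep it fixed, and to introduce an auxiliary $C^*$-algebra as a second coefficient.

Let $D$ be a separable $G$-$C^*$-algebra. A \emph{covariant pair} $(\rho,u)$ for $D$ consists of a possibly degenerate $*$-representation of $D$ on $H$ and a unitary representation of $G$ on $H$, with $u_g\rho(d)u_g^*=\rho(g(d))$. Given such a pair and $F\in\W$, the formulas
\begin{equation}\label{eq-mu}
\mu(a\otimes d)=\pi(a)\rho(d),\qquad V_g=v_gu_g
\end{equation}
define a covariant representation of $A\odot D$ on $F$.

We may use covariant pairs on any separable, infinite-dimensional Hilbert space, by identifying it with $H$. Norms of operators on $F$ do not depend on the identification. More generally $\|JSJ^*\|=\|S\|$ for $S\in\Bdd(F)$ and any isometry $J\in\Bdd(H)$, so none of the norms below is changed if a summand with $\rho=0$ is added to the pair.

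\begin{definition}
Denote by $A_D$ the Hausdorff completion of $A\odot D$ in the seminorm $\sup\|\mu(b)\|$, the supremum being over all $F\in\W$ and all covariant pairs. Let
\[
\Psi(D)=L^1_w(G,A_D),
\]
and let $\Phi(D)$ be the completion of $C_c(G,A_D)$ in the seminorm
\[
\|x\|_\Phi=\sup\Bigl\|\int_G\mu(x(g))V_g\,dg\Bigr\| ,
\]
with the same supremum. Denote by $\theta_D\colon\Psi(D)\to\Phi(D)$ the natural contractive homomorphism.
\end{definition}

The diagonal action of $G$ on $A_D$ is strongly continuous, as one checks on elementary tensors. It is isometric because of condition (c) in Definition~\ref{def-controlled}: it is implemented on $F$ by the isometries $V_g$ in the first case, and by the isometries $u_g$ in the second.

Covariant pairs pull back along equivariant $*$-homomorphisms. So $\Psi$ and $\Phi$ are functors to Banach algebras and contractive homomorphisms, and $\theta$ is a natural transformation. When $D=\C$ the operator $\rho(1)$ is a projection that commutes with $u$, and all the suprema can be taken over pairs with $\rho(1)=1$. Hence $\theta_\C$ is the natural map
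\begin{equation}\label{eq-theta-C}
L^1_w(G,A)\longrightarrow\B .
\end{equation}

A functor on separable $G$-$C^*$-algebras is \emph{stable} if it inverts the inclusion
\[
D\otimes\Cpt(H_1)\longrightarrow D\otimes\Cpt(H_1\oplus H_2)
\]
for all separable $G$-Hilbert spaces $H_1\ne0$ and $H_2$. We shall use the universal property of Kasparov's category, much as it is used in \cite{BEW} for $C^*$-completions.

\begin{theorem}[{\cite{Thomsen}, \cite[Theorem 6.6]{Meyer}}]\label{thm-universal}
Every homotopy invariant, split exact and stable functor from separable $G$-$C^*$-algebras to an additive category factors through $KK^G$. \qed
\end{theorem}

\begin{proposition}\label{prop-descent}
The functors $K_*\circ\Psi$ and $K_*\circ\Phi$ are homotopy invariant, split exact and stable.
\end{proposition}

\begin{proof}
Let $\Lambda$ be either $\Psi$ or $\Phi$. The functions $g\mapsto\varphi(g)\,a\otimes d$, with $\varphi\in C_c(G)$, span a dense subspace of $\Lambda(D)$. For fixed $\varphi$ and $a$, the norm of such a function is at most a constant times $\|d\|$. So a homotopy of equivariant $*$-homomorphisms induces a pointwise norm-continuous path of contractive homomorphisms. This proves homotopy invariance.

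Let $q\colon D\to D/I$ be a quotient map with an equivariant $*$-homomorphic section $s$. Every covariant pair for $I$ extends to one for $D$, so the map $\Lambda(I)\to\Lambda(D)$ is isometric. The bounded operator $1-\Lambda(sq)$ is the identity on the kernel of $\Lambda(q)$. It maps the dense subspace above into $\Lambda(I)$, and hence maps all of $\Lambda(D)$ into $\Lambda(I)$. So
\[
0\longrightarrow\Lambda(I)\longrightarrow\Lambda(D)\longrightarrow\Lambda(D/I)\longrightarrow0
\]
is a split exact sequence of Banach algebras, and it gives a split exact sequence in $K$-theory.

To prove stability, suppose first that $G$ acts trivially on $H_1$, and choose an orthonormal basis of $H_1$. The matrix units act as contractive multipliers of $\Lambda(D\otimes\Cpt(H_1))$. The corner embedding of $\Lambda(D)$ is isometric, because each covariant pair $(\rho,u)$ for $D$ gives the pair $(\rho\otimes\mathrm{id},u\otimes1)$ for $D\otimes\Cpt(H_1)$. Hence $\Lambda(D\otimes\Cpt(H_1))$ is the closure of an increasing union of closed subalgebras isomorphic to $M_n(\Lambda(D))$. By the continuity of $K$-theory, the corner embedding induces an isomorphism. Stability for trivial actions on $H_1$ and $H_2$ follows.

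In general, let $\sigma$ be the representation of $G$ on $H_1$. If $(\rho,u)$ is a covariant pair for $D\otimes\Cpt(H_1)$, let $\bar\sigma_g$ be the unitary operator by which the multiplier $1\otimes\sigma_g$ acts on the essential subspace of $\rho$, extended by the identity on the complement. Then $(\rho,u)\mapsto(\rho,\bar\sigma^*u)$ is a bijection onto the covariant pairs for the action that is trivial on $H_1$. It follows that the substitution
\[
x(g)\longmapsto x(g)(1\otimes\sigma_g)
\]
is an isometric algebra isomorphism between the versions of $\Lambda(D\otimes\Cpt(H_1))$ for the two actions. These isomorphisms are compatible with the inclusion of $H_1$ into $H_1\oplus H_2$, so we are reduced to the case already treated.
\end{proof}

\section{Proper Algebras and K-Amenability}

For a Banach algebra $B$ we shall write $B^+$ for the algebra with a unit adjoined, and $GL_n(B)$ for the group of invertible elements in $1+M_n(B)$. Thus $K_{j+1}(B)=\varinjlim_n\pi_j(GL_n(B))$ for $j\ge0$, and by Bott periodicity these groups account for all of $K_*(B)$.

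We shall use the following fact about approximation here and in Section~\ref{sec-multiplier}. Let $C\to B$ be a homomorphism with dense range, and let a continuous map from a finite polyhedron to $GL_n(B)$ be given. Since $GL_n(B)$ is open in $1+M_n(B)$, the map is homotopic to one that comes from a piecewise linear map into $1+M_n(C)$. If such a piecewise linear lift is already given on a subpolyhedron, it can be kept.

The next lemma, and its application to proper algebras, are adapted from Lafforgue's treatment of unconditional completions \cite[Section 1.7]{Lafforgue}.

\begin{lemma}\label{lem-spectral}
Let $\theta\colon B_1\to B_2$ be a continuous homomorphism of Banach algebras with dense range, and let $C$ be a dense subalgebra of $B_1$. Suppose that for all $f,f'\in C$ there is a constant $c$ such that
\[
\|fxf'\|\le c\,\|\theta(x)\|\qquad(x\in C).
\]
Then $\theta$ induces an isomorphism in $K$-theory.
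\end{lemma}

\begin{proof}
For $z\in M_n(C)$ the hypothesis gives $\|z^{m+2}\|\le c'\|\theta(z)^m\|$, with $c'$ independent of $m\ge1$. So $z$ and $\theta(z)$ have the same spectral radius. Suppose that $a\in M_n(C)$ and that $1+\theta(a)$ is invertible. Choose $b\in M_n(C)$ so that the images of $(1+a)(1+b)-1$ and $(1+b)(1+a)-1$ have norm less than one. These two elements then have spectral radius less than one over $B_1$, so $1+a$ is invertible over $B_1$.

Thus an element of $1+M_n(C)$ is invertible over $B_1$ if and only if it is invertible over $B_2$. Piecewise linear approximation of spheres and discs now shows that $GL_n(B_1)\to GL_n(B_2)$ induces isomorphisms on all homotopy groups.
\end{proof}

A $G$-$C^*$-algebra $D$ is \emph{proper} if there is a locally compact, proper $G$-space $Z$ and a nondegenerate, equivariant $*$-homomorphism from $C_0(Z)$ to the center of the multiplier algebra of $D$.

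\begin{proposition}\label{prop-proper}
If $D$ is proper, then $\theta_D$ induces an isomorphism in $K$-theory.
\end{proposition}

\begin{proof}
Representations of $D$ extend to its multipliers, so $C_0(Z)$ acts on $A_D$ by bounded central multipliers. Let $C$ be the set of those $f\in C_c(G,A_D)$ for which $\chi f=f$ for some $\chi\in C_c(Z)$. This is a dense subalgebra of $\Psi(D)$, and we shall verify the hypothesis of Lemma~\ref{lem-spectral}. Fix $f,f'\in C$, and write $y=fxf'$.

Choose $\chi\in C_c(Z)$ with $\chi f=f$ and $\chi f'=f'$. Then choose $\chi'\in C_c(Z)$ equal to $1$ on $(\operatorname{supp}f')^{-1}\operatorname{supp}\chi$, so that $f'(g)=g(\chi')f'(g)$ for all $g$. The convolution formula gives
\[
y(g)=\chi\, g(\chi')\,y(g).
\]
Since the action on $Z$ is proper, $y$ is supported in a compact set $Q\subseteq G$ that does not depend on $x$. It therefore suffices to prove that
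\begin{equation}\label{eq-pointwise}
\|\mu(y(g))V_g\|\le c\,\|x\|_\Phi\qquad(g\in Q)
\end{equation}
for all the representations \eqref{eq-mu}, with $c$ depending only on $f$ and $f'$. Indeed $\|V_g^{-1}\|\le w(g^{-1})$ is bounded on $Q$.

Suppose that $G$ is discrete. Consider the covariant pair $(\rho\otimes1,u\otimes\lambda)$ on $H\otimes\ell^2(G)$, and the isometries $J_g\xi=\xi\otimes\delta_g$. If $S$ is the operator by which $y$ acts on $F$ for this pair, then $J_g^*SJ_e=\mu(y(g))V_g$. So the left side of \eqref{eq-pointwise} is at most $\|f\|_\Phi\|x\|_\Phi\|f'\|_\Phi$.

Suppose that $G$ is not discrete, and choose $p$ with $L^p(G;F)\in\W$. Fix a unit vector $\zeta\in F$. For $b\in C_c(G,A_D)$ define $\xi_b\in L^p(G;F)$ by
\[
\xi_b(g)=\mu(b(g))V_g\zeta .
\]
Covariance shows that the operator by which $x$ acts on $L^p(G;F)$ carries $\xi_b$ to $\xi_{xb}$. Hence
\[
\|\xi_{xf'}\|_p\le\|x\|_\Phi\,\|\xi_{f'}\|_p\le c_1\|x\|_\Phi .
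\]
For $g\in Q$, H\"older's inequality on the compact set $(\operatorname{supp}f)^{-1}Q$ gives
\[
\|\xi_y(g)\|=\Bigl\|\int_G\mu(f(s))V_s\,\xi_{xf'}(s^{-1}g)\,ds\Bigr\|\le c_2\|\xi_{xf'}\|_p .
\]
The constants involve only the maxima of $\|f\|$, $\|f'\|$, $w$ and the modular function on fixed compact sets, and powers of the measures of these sets with exponents in $[0,1]$. They can therefore be chosen independently of $F$, $p$ and $(\rho,u)$. This proves \eqref{eq-pointwise}.
\end{proof}

A continuous action on a $\cat(0)$ cube complex is \emph{metrically proper} if the edge-path distance $d(x_0,gx_0)$ is a proper function of $g$. For bounded geometry complexes this is the usual notion of properness. The function is conditionally of negative type, so a group with such an action has the Haagerup property \cite{NR}.

\begin{theorem}[Higson and Kasparov \cite{HK}]\label{thm-HK}
If $G$ has the Haagerup property, then there is a separable, proper $G$-$C^*$-algebra $D$, and there are classes in $KK^G(\C,D)$ and $KK^G(D,\C)$, whose product is $1\in KK^G(\C,\C)$. \qed
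\end{theorem}

\begin{proof}[Proof of Theorem A]
Regard $D\mapsto K_*(\theta_D)$ as a functor into the additive category whose objects are homomorphisms of graded abelian groups. By Proposition~\ref{prop-descent} and Theorem~\ref{thm-universal} it factors through $KK^G$. So if $D$ is the algebra in Theorem~\ref{thm-HK}, then $K_*(\theta_\C)$ is a retract of $K_*(\theta_D)$. The latter is an isomorphism by Proposition~\ref{prop-proper}, and a retract of an isomorphism is an isomorphism. Hence \eqref{eq-theta-C} induces an isomorphism in $K$-theory. The assertion about $L^1_w(G,A)\to L^1(G,A)$ is the special case given by Example~\ref{examples}(a).
\end{proof}

The proof applies to every group that satisfies the conclusion of Theorem~\ref{thm-HK}. Here are some consequences.

\begin{corollary}
Let $G$ be as in Theorem~\textup{A}.
\begin{enumerate}[\rm(a)]
\item If $1\le p<\infty$ and $A$ is a closed, nondegenerate algebra of operators on a $\sigma$-finite $L^p$-space, then $F^p(G,A)\to F^p_r(G,A)$ induces an isomorphism in $K$-theory.
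\item If $A$ is a $C^*$-algebra on which $G$ acts by $*$-automorphisms, then every absorbing completion of $C_c(G,A)$ has the same $K$-theory as the reduced $C^*$-crossed product.
\item The $K$-theory of $F^p_r(G)$ is independent of $p\in[1,\infty)$. It is unchanged if one completes in the supremum of the convolution norms for any nonempty set of exponents. \qed
\end{enumerate}
\end{corollary}

For locally compact groups with the Haagerup property, part (c) answers the second and third of the problems that conclude \cite{LiaoYu}.

\begin{remark}
Neither Theorem~A nor Theorem~B holds for arbitrary completions. Let $G$ be a nonabelian free group, and complete $\C[G]$ in the direct sum of the regular and trivial representations. The result is $C^*_r(G)\oplus\C$. The class of the projection $(0,1)$ does not come from $\ell^1(G)$, because $K_0(\ell^1(G))\to K_0(C^*_r(G))$ is injective.
\end{remark}

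\section{The Julg-Valette Homotopy and Invertible Matrices}

From now on $G$ will be countable and discrete.

\begin{definition}
A \emph{multiplier completion} of $C_c(G,A)$ is a completion for which there is a constant $c$ with $\|\varphi f\|\le c\,\varphi(e)\|f\|$ for all $f\in C_c(G,A)$ and all positive-definite functions $\varphi$ on $G$.
\end{definition}

By polarization, every matrix coefficient of a unitary representation with respect to two unit vectors then acts with norm at most $2c$. Every absorbing completion is a multiplier completion: tensor $u$ with the cyclic representation associated to $\varphi$, and compress. The converse is false, as the following example shows. It is modelled on Varopoulos's criterion for operator algebras \cite{Varopoulos}.

\begin{example}
Let $G=\Z$ act trivially on the convolution algebra $A=\ell^1(\Z)$, and let $\B=C(\mathbb T,A)$. By Bochner's theorem this is a multiplier completion. Suppose that it were absorbing. Choose distinct points $z_1,\dots,z_N\in\mathbb T$, and write $f_i(z)=f(z_iz)$ for $f\in\B$. Tensor $u$ with the direct sum of the characters $z_i$, insert a unitary matrix $(T_{ij})$ between the images of $f$ and $f'$, and compress by the unit vector $N^{-1/2}(1,\dots,1)$. We obtain
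\[
\Bigl\|N^{-1}\sum_{i,j}T_{ij}\,f_if'_j\Bigr\|\le c\,\|f\|\,\|f'\|,
\]
with $c$ independent of $N$. Now take $f$ and $f'$ of norm one with $f(z_i)=\delta_i$ and $f'(z_j)=\delta_{jN}$, and take $T$ to be the Fourier matrix. Evaluation at $z=1$ shows that the left side is at least $\sqrt N$, which is a contradiction.
\end{example}

Let $G$ act on a tree, not necessarily properly. Fix a base vertex $o$, and write $\ell(g)=d(o,go)$. We begin by recalling the deformation of \cite{JV,PS}, in the form of a product of rotations; compare \cite[Section 6]{BGH}.

Let $\mathfrak E$ be the Hilbert space of antisymmetric, square-summable functions on the oriented edges. Each oriented edge $\varepsilon$ determines a unit vector $\delta_\varepsilon$, which changes sign when the edge is reversed. Let $\mathfrak H=\C\xi\oplus\mathfrak E$, where $\xi$ is a unit vector, and let $\sigma_1$ be the natural representation of $G$ on $\mathfrak H$, in which $\xi$ is fixed. For $r\in[0,1]$ let $W_r(\varepsilon)$ be the rotation
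\[
\xi\longmapsto r\xi+\sqrt{1-r^2}\,\delta_\varepsilon,\qquad
\delta_\varepsilon\longmapsto-\sqrt{1-r^2}\,\xi+r\delta_\varepsilon ,
\]
extended by the identity on the complement of this plane. Reversing the edge inverts the rotation. So the product
\[
W_r(x,x')=W_r(\varepsilon_1)\cdots W_r(\varepsilon_m)
\]
along an edge-path from $x$ to $x'$ depends only on $x$ and $x'$, and the formula
\[
\sigma_r(g)=W_r(o,go)\,\sigma_1(g)
\]
defines a unitary representation of $G$. We shall also write $\sigma'(g)$ for the operator that agrees with $\sigma_1(g)$ on $\mathfrak E$ and is zero on $\xi$.

Put $\xi_x=W_0(o,x)\xi$. Then $\xi_o=\xi$, while for $x\neq o$ we have $\xi_x=\delta_\varepsilon$, where $\varepsilon$ is the last edge of the geodesic from $o$ to $x$. So the vectors $\xi_x$ form an orthonormal basis of $\mathfrak H$, and $\sigma_0(g)\xi_x=\xi_{gx}$. The following facts about matrices in this basis are now immediate.

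\begin{lemma}\label{lem-JV}
\begin{enumerate}[\rm(a)]
\item The matrices $\sigma_r(g)$ and $\sigma'(g)$ have finitely many nonzero entries in each row and column.
\item For fixed $g$, the entries of $\sigma_r(g)-\sigma'(g)$ are continuous in $r$, and vanish outside a finite set of positions that is independent of $r$.
\item The $(x,x')$-entries of $\sigma_0(g)$ and $\sigma'(g)$ vanish if $\ell(g)>d(o,x)+d(o,x')$. \qed
\end{enumerate}
\end{lemma}

Let $\B$ be a multiplier completion, and write $C=C_c(G,A)$. The formulas
\[
\alpha_r(a\delta_g)=a\delta_g\otimes\sigma_r(g),\qquad
\beta(a\delta_g)=a\delta_g\otimes\sigma'(g)
\]
define homomorphisms from $C$ to the algebra of row- and column-finite matrices over $C$, indexed by the vertices. We extend them to $C^+$ by $\alpha_r(1)=\beta(1)=1$, and then to $M_n(C^+)$.

Each matrix entry of $\alpha_r(f)$ or $\beta(f)$ is obtained from $f\in C$ by multiplying by a coefficient of a unitary representation. So each entry extends to a bounded linear map on $M_n(\B^+)$, and the matrices $\alpha_r(b)$ and $\beta(b)$ are defined for all $b\in M_n(\B^+)$. These matrices need not be bounded operators in any sense, and in general we cannot multiply them. The point of the next lemma is that the resolvent identity nevertheless survives.

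\begin{lemma}\label{lem-resolvent}
Let $a\in M_n(C^+)$ be invertible over $\B^+$, and let $k_r=\alpha_r(a)-\beta(a)$. Then
\[
\beta(a^{-1})-\alpha_r(a^{-1})=\alpha_r(a^{-1})\,k_r\,\beta(a^{-1})=\beta(a^{-1})\,k_r\,\alpha_r(a^{-1}).
\]
\end{lemma}

\begin{proof}
The products make sense because $k_r$ has only finitely many nonzero entries. We shall omit the subscript $r$. Fix a Banach algebra norm on $M_n(\B^+)$, and choose $b\in M_n(C^+)$ so close to $a^{-1}$ that $y=1-ba$ and $y'=1-ab$ have norm less than one. Note that $yb=by'$. Form the following formal power series in a variable $z$, with coefficients in $M_n(C^+)$:
\[
R=(1-zy)^{-1},\qquad R'=(1-zy')^{-1},\qquad f=Rb=bR'.
\]
They satisfy
\[
zfa=1-(1-z)R,\qquad zaf=1-(1-z)R'.
\]
Applied coefficientwise, $\alpha$ and $\beta$ are homomorphisms on formal power series. Therefore
\begin{align*}
z\,\alpha(f)\,k\,\beta(f)
&=\alpha(zfa)\,\beta(f)-\alpha(f)\,\beta(zaf)\\
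&=\beta(f)-\alpha(f)+(1-z)\,\alpha(R)\bigl(\alpha(b)-\beta(b)\bigr)\beta(R').
\end{align*}
Every matrix entry of $\alpha(R)$, $\beta(R')$, $\alpha(f)$ and $\beta(f)$ is a power series that converges in $M_n(\B^+)$ on a disc of radius greater than one. The matrices $k$ and $\alpha(b)-\beta(b)$ have only finitely many nonzero entries. So every entry of the displayed identity involves only finite sums of products of such series, and we may set $z=1$. The last term vanishes, and $f(1)=a^{-1}$. This proves the first equality. The second follows on interchanging $\alpha$ and $\beta$.
\end{proof}

Denote by $\B_{\le m}$ the closure in $\B$ of the space of those $f\in C$ that are supported in $\{g:\ell(g)\le m\}$. Note that $\B_{\le m}\B_{\le m'}\subseteq\B_{\le m+m'}$.

\begin{proposition}\label{prop-kappa}
Let $S\subseteq G$ be finite and let $n\ge1$. There are integers $N$ and $m$ with the following property. For every multiplier completion $\B$, and every $a\in1+M_n(C)$ that is invertible over $\B^+$ with $a-1$ supported in $S$, there is a path $\kappa_r(a)\in GL_N(\B)$, $0\le r\le1$, such that:
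\begin{enumerate}[\rm(a)]
\item $\kappa_r(a)$ is jointly continuous in $r$ and $a$, and is compatible with the natural maps between multiplier completions;
\item $\kappa_1(a)=a\oplus1$ and $\kappa_r(1)=1$;
\item the entries of $\kappa_r(a)-1$ lie in $\B_{\le m}$ for all $r$; and
\item the entries of $\kappa_0(a)^{-1}-1$ lie in $\B_{\le m}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem-JV}(b) there is a projection $P$ onto the span of finitely many basis vectors, the first of which is $\xi$, such that $k_r=Pk_rP$ for all $r$ and all the elements $a$ under consideration. Let $N=n\operatorname{rank}(P)$, and put
\[
X_r=P\alpha_r(a^{-1})P,\qquad Y=P\beta(a^{-1})P,\qquad \kappa_r(a)=1+k_rY .
\]
By Lemma~\ref{lem-resolvent} we have $Y-X_r=X_rk_rY=Yk_rX_r$. It follows that $\kappa_r(a)$ is invertible, with inverse $1-k_rX_r$.

Item (a) is clear from the formula. If $a=1$ then $k_r=0$. If $r=1$, then the only nonzero entry of $k_r$ is $a-1$, in position $(o,o)$. The row of $Y$ indexed by $o$ is that of the identity matrix, since $a^{-1}\in1+M_n(\B)$. This proves (b). By Lemma~\ref{lem-JV}(c), the entries of $Y$ and $X_0$ lie in $\C+\B_{\le m'}$, for some $m'$ that depends only on $P$. The entries of $k_r$ belong to $C$ and are supported in $S$. This proves (c) and (d).
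\end{proof}

\section{Multiplier Completions of Cubical Groups}\label{sec-multiplier}

We shall use the paths $\kappa_r$ to show that exponential decay along a tree, at any prescribed rate, can be imposed without changing $K$-theory. For the action of $\Z$ on a line this is a form of Bost's Oka principle \cite{Bost}. We continue with the notation of the last section.

\begin{definition}
For $t>0$, denote by $\B_t$ the completion of $C$ in the seminorm
\[
\|f\|_t=\inf\sum_{m\ge0}e^{tm}\|f_m\|_\B ,
\]
where the infimum is over all finite decompositions $f=\sum f_m$ in $C$ with $f_m$ supported in $\{g:\ell(g)\le m\}$.
\end{definition}

The seminorm is submultiplicative, because $\ell$ is subadditive. Pointwise multiplication does not enlarge supports, so $\B_t$ is again a multiplier completion. We have $\|f\|_\B\le\|f\|_t$ always, and $\|f\|_t\le e^{tm}\|f\|_\B$ if $f$ is supported where $\ell\le m$. So there is a natural map $\B_t\to\B$, and it restricts to Banach space isomorphisms
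\begin{equation}\label{eq-bounded-part}
(\B_t)_{\le m}\stackrel{\cong}{\longrightarrow}\B_{\le m}.
\end{equation}

\begin{theorem}\label{thm-oka}
For every action of $G$ on a tree, every multiplier completion $\B$ and every $t>0$, the map $\B_t\to\B$ induces an isomorphism in $K$-theory.
\end{theorem}

\begin{proof}
Let $a\colon Z\to1+M_n(C)$ be a piecewise linear map on a finite polyhedron, whose values are invertible over $\B^+$. All the elements $a(z)-1$ are supported in a single finite set, so Proposition~\ref{prop-kappa} applies. By part (c) of that proposition and \eqref{eq-bounded-part}, the map $(z,r)\mapsto\kappa_r(a(z))$ has a continuous lift
\[
\widetilde\kappa\colon Z\times[0,1]\longrightarrow1+M_N\bigl((\B_t)_{\le m}\bigr).
\]
Taking $m$ large enough, we have $\widetilde\kappa(z,1)=a(z)\oplus1$.

The lift is invertible over $\B_t^+$ in two cases. The first is when $r=0$: by part (d) the inverse lifts too, and the two lifts are mutually inverse because \eqref{eq-bounded-part} is injective with $2m$ in place of $m$. The second is when $a(z)$ is invertible over $\B_t^+$: by naturality, $\widetilde\kappa(z,r)$ is then the path that Proposition~\ref{prop-kappa} provides for the completion $\B_t$.

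To prove surjectivity, represent a class in $\pi_j(GL_n(\B))$ by a based, piecewise linear map $a$ on $S^j$. Then $\widetilde\kappa(\,\cdot\,,0)$ is a based map into $GL_N(\B_t)$, whose image in $GL_N(\B)$ is homotopic to $a\oplus1$.

To prove injectivity, represent a class in the kernel by a piecewise linear map $a\colon S^j\to1+M_n(C)$ with values invertible over $\B_t^+$. After increasing $n$, it extends to a piecewise linear map on the disc $D^{j+1}$ with values invertible over $\B^+$. The restriction of $\widetilde\kappa$ to
\[
S^j\times[0,1]\ \cup\ D^{j+1}\times\{0\}
\]
takes values in $GL_N(\B_t)$, and is a null-homotopy of $a\oplus1$.
\end{proof}

Since $\B_t$ is a completion of the same kind as $\B$, the theorem can be applied to several trees in succession.

\begin{proof}[Proof of Theorem B]
Write $G$ as an increasing union of finitely generated subgroups. Both $\ell^1(G,A)$ and $\B$ are the closures of the unions of the corresponding closed subalgebras, and the hypotheses pass to these. By the continuity of $K$-theory we may therefore assume that $G$ is finitely generated.

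Fix a vertex $x_0$ of the cube complex, and let $L(g)=d(x_0,gx_0)$. This is the number of hyperplanes that separate $x_0$ from $gx_0$. Each of them is a translate of a hyperplane that separates $x_0$ from $sx_0$ for some generator $s$. So only finitely many orbits of hyperplanes occur, say $\mathcal O_1,\dots,\mathcal O_q$.

By hypothesis the hyperplanes in $\mathcal O_i$ are pairwise disjoint. Since each of them separates the complex, they are the edges of a tree whose vertices are the components of their complement. The group $G$ acts on this tree. If the component containing $x_0$ is taken as base vertex, then the associated function $\ell_i(g)$ counts the hyperplanes in $\mathcal O_i$ that separate $x_0$ from $gx_0$. Hence
\[
L=\ell_1+\dots+\ell_q .
\]
As the action is proper and the complex has bounded geometry, the number of elements with $L(g)\le m$ grows at most exponentially in $m$. Fix $t>0$ with
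\begin{equation}\label{eq-summable}
\sum_{g\in G}e^{-tL(g)}<\infty .
\end{equation}

Let $\B^0=\B$, and let $\B^i=(\B^{i-1})_t$, formed using the $i$th tree. By Theorem~\ref{thm-oka} the map $\B^q\to\B$ induces an isomorphism in $K$-theory. We claim that there is a constant $c'$ such that
\begin{equation}\label{eq-decay}
\|f(g)\|\le c'\,e^{-t(\ell_1+\dots+\ell_i)(g)}\,\|f\|_{\B^i}
\end{equation}
for all $f\in C$, all $g\in G$ and all $i$. When $i=0$ this holds because $\delta_g$ is a coefficient of the regular representation, so that
\[
\|f(g)\|\le c\,\|f(g)\delta_g\|_\B\le 2c^2\|f\|_\B.
\]
For the inductive step, let $f=\sum f_m$, with $f_m$ supported where $\ell_i\le m$. Only the terms with $m\ge\ell_i(g)$ contribute to $f(g)$, and
\[
\sum_{m\ge\ell_i(g)}\|f_m\|_{\B^{i-1}}\le e^{-t\ell_i(g)}\sum_m e^{tm}\|f_m\|_{\B^{i-1}} .
\]
The claim follows.

By \eqref{eq-summable} and \eqref{eq-decay}, the identity map on $C$ extends to a bounded homomorphism $\B^q\to\ell^1(G,A)$. In the other direction, $\|a\delta_g\|_{\B^q}\le c\,w(g)\|a\|$, where $w=e^{tL}$. We obtain homomorphisms
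\[
\ell^1_w(G,A)\longrightarrow\B^q\longrightarrow\ell^1(G,A)\longrightarrow\B .
\]
We have seen that the composition of the last two induces an isomorphism in $K$-theory. So does the composition of the first two. Indeed $\ell^1(G,A)$ is itself a multiplier completion, and the construction of $\B^q$, applied to it, produces $\ell^1_w(G,A)$. The middle map is therefore both injective and surjective in $K$-theory, and it follows that the last map induces an isomorphism.
\end{proof}

\end{document}
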